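\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}

\title{The M\"obius function on context-free sets of integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the M\"obius function is orthogonal to every set of integers whose base-$q$ expansions form a context-free language. Neither determinism nor unambiguity is assumed, and such sets can have full entropy. The proof combines an approximation theorem for context-free languages with a type II estimate for two short windows of digits. The latter uses the zero-free half-plane recently established for Dirichlet $L$-functions.
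\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The M\"obius randomness principle predicts that $\mu$ does not correlate with any sequence of low complexity. One way to measure complexity is by the machine needed to compute the $n$th term from the digits of $n$ in a fixed base $q\ge2$. In \cite{MR1,MR2}, Mauduit and Rivat developed a method which treats the sum of digits and the Rudin--Shapiro sequence. Building on it, M\"ullner \cite{Mu} proved that $\mu$ is orthogonal to every automatic sequence. In other words, $\mu$ has mean zero on every set of integers whose expansions form a regular language. For other models of computation, Green \cite{Gr} treated circuits of bounded depth and Bourgain \cite{Bo} treated all Walsh functions.

Regular languages are the first level of the Chomsky hierarchy. The second level consists of the context-free languages, those accepted by nondeterministic pushdown automata. It has been known since Hartmanis and Shank \cite{HS} and Sch\"utzenberger \cite{Sc} that the primes do not form such a language. These arguments use pumping, which produces only a sparse set of integers, so they give no information on correlations. Pseudorandomness in connection with context-free languages has been studied in its own right by Yamakami \cite{Ya}.

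We call $E\subset\N$ \emph{context-free in base $q$} if the base-$q$ expansions of its elements form a context-free language. We show that the randomness principle holds for all these sets.

\begin{theorem}\label{main}
Let $E$ be context-free in base $q$, or a finite Boolean combination of such sets. Then, uniformly in $\vartheta\in\R$,
\[
\sum_{n\le x,\ n\in E}\mu(n)e(\vartheta n)=o(x)\qquad(x\to\infty).
\]
The same holds for the Liouville function $\lambda$.
\end{theorem}

The grammar may even change and grow with the number of digits.

\begin{theorem}\label{uniform}
Fix $q\ge2$, $r\ge1$ and $\kappa,\varepsilon\in(0,1)$, and let $N$ be large enough. Let $G_1,\dots,G_r$ be grammars in Chomsky normal form, each with at most $N^{1-\kappa}$ nonterminals. Suppose that $|f(n)|\le1$ for $0\le n<q^N$, and that $f(n)$ depends only on which of the $G_i$ generate the $N$-digit word of $n$. Then for every interval $\mathcal I\subset[1,q^N)$ and every $\vartheta\in\R$,
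\[
\Big|\sum_{n\in\mathcal I}\mu(n)f(n)e(\vartheta n)\Big|\le\varepsilon q^N .
\]
The same holds for $\lambda$.
\end{theorem}

\begin{remark}
Suppose that a nondeterministic pushdown automaton reads $n$ and is asked whether $n$ has an even number of prime factors, counted with multiplicity. By Theorem \ref{main}, it is right on a set of density exactly $1/2$.
\end{remark}

Context-free sets need not be automatic, and their indicator sequences can have full entropy (Section \ref{entropy}). Theorem \ref{main} is therefore not a special case of \cite{Mu}, nor of Sarnak's conjecture. It fails at the next level of the Chomsky hierarchy (Section \ref{limits}).

\section{Notation}

We write $e(x)=\exp(2\pi ix)$. A function is \emph{$1$-bounded} if its modulus is at most $1$. Functions on $\R$ are measurable, and $\|\cdot\|$ is the norm of $L^2(\R)$. We give the proofs for $\mu$. They apply to $\lambda$ with only trivial simplifications.

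The \emph{$N$-digit word} of $n=\sum_{i<N}\epsilon_iq^i$ is $\epsilon_{N-1}\cdots\epsilon_0$. A \emph{window} is a nonempty interval of positions in $\{0,\dots,N-1\}$. A grammar is in Chomsky normal form if each rule replaces a nonterminal either by two nonterminals or by one letter. Every context-free language without the empty word has such a grammar.

Let $H,R,L$ be positive integers. An \emph{$(H,R,L)$-product} is a function $n\mapsto a(n)b(n)$ on $\Z$, where $a$ and $b$ are $1$-bounded and
\[
a(n)\text{ depends only on }\lfloor n/H\rfloor,\qquad
b(n)\text{ depends only on }\big(n\bmod R,\ \lfloor n/RL\rfloor\big).
\]
When $H,R,L$ are powers of $q$, this says that $a$ ignores the lowest $\log_qH$ digits and that $b$ ignores some window of $\log_qL$ digits.

For a large integer $P$, we let $\cP$ be the set of primes in $(P,2P]$ and $\E_p$ the average over $\cP$. We put
\[
F_P(n)=\sum_{p\in\cP,\ p\mid n}\mu(n/p).
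\]
If $P\ge X^\delta$ and $X\ge4$, then $|F_P(n)|\le2/\delta$ for $n\le4X$.

A function $s$ on $\R$ is \emph{$(\ell,\rho)$-slow} if it is $1$-bounded and $|s(y+u)-s(y)|\le\rho$ for all real $y$ and all \emph{integers} $|u|\le\ell$. A function $A$ on $\R$ has property $\cH(Y,\ell,\rho,\eta)$ if it is $1$-bounded, is supported in $[0,Y]$, and there are $(\ell,\rho)$-slow functions $s_p$, $p\in\cP$, such that
\begin{equation}\label{H}
\int\big|\E_p\,A(py)s_p(y)\big|^2dy\ \ge\ \eta\,\frac YP .
\end{equation}

\section{Overview of the proof}

The words of length $N$ in a context-free language form a union of $O(N^2)$ sets. Each set is defined by one condition inside a window and one condition outside it. This is the decomposition behind the interchange lemma \cite{ORW}. For an ambiguous grammar these sets overlap, so cancellation on each of them says nothing about their union. They also refer to different windows.

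We deal with this in two steps. First, almost any two short windows are separated by a node of a given derivation tree (Lemma \ref{tree}). Once the digits outside two suitable windows are fixed, the language is therefore close to a union of $t=O(N^2)$ rectangles for one and the same pair of variables. Second, such a union is close on average to a sum of about $\exp(t^{1/3})$ products (Lemma \ref{rect}). This lemma is an algebraic form of the quantum protocol of Bottesch, Gavinsky and Klauck \cite{BGK} for disjointness under product distributions. It uses the sampling argument of Babai, Frankl and Simon \cite{BFS}, and Chebyshev polynomials as in \cite{LN}. The exponent $1/3$ matters, since we can afford only $\exp(o(N))$ products.

The price is that both factors of each product depend arbitrarily on most of the digits. We need a type II estimate with a power saving for such products. It contains a form of the local Fourier uniformity studied by Matom\"aki, Radziwi\l\l\ and Tao \cite{MRT}, but here there is no frequency to work with. Walsh \cite{W1,W2} had the idea of lifting relations between local frequencies to larger and larger scales. We show that such a lifting can be done for arbitrary bounded functions, with polynomial losses (Lemma \ref{lift}). At a large enough scale the dilations can be treated as continuous, and the Mellin transform produces a phase $y^{it}$ (Proposition \ref{inverse}). This phase is excluded by a Dirichlet polynomial argument in the manner of \cite{MaRa} (Lemma \ref{short}). That is the only place where the zero-free half-plane of \cite{OAI} is used.

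Section \ref{prepG} contains the combinatorial lemmas and Section \ref{prepII} the analytic ones. We bound the type II sums in Section \ref{typeII} and pass to the M\"obius function in Section \ref{end}. In Section \ref{windows} we choose the windows and prove Theorems \ref{main} and \ref{uniform}. Sections \ref{entropy} and \ref{limits} discuss the scope of these results.

\section{Preparatory work on grammars}\label{prepG}

Take a derivation tree of a word of length $N$ for a grammar in Chomsky normal form. Each node covers a window. Two such windows are nested or disjoint, and a node covering at least two positions is split into two adjacent windows by its children. We say that a window $I$ \emph{separates} $W$ and $W'$ if it contains one of them and is disjoint from the other.

\begin{lemma}\label{tree}
Let $W_1,\dots,W_J$ be disjoint windows. In any derivation tree, all but at most $2J$ of the pairs $\{W_i,W_j\}$ are separated by the window of some node.
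\end{lemma}

\begin{proof}
Let $I_i$ be the smallest window of a node that contains $W_i$. If $|W_i|=1$, then $I_i=W_i$. Otherwise $W_i$ contains the two positions adjacent to the split of $I_i$. Hence the $I_i$ are distinct.

Suppose that $\{W_i,W_j\}$ is not separated. Then $I_i$ meets $W_j$ and $I_j$ meets $W_i$. So $I_i$ and $I_j$ are nested, say $I_i\subsetneq I_j$. By minimality of $I_j$, the window $W_j$ is not contained in $I_i$, and so it straddles one of the two ends of $I_i$. For each $i$ this leaves at most two values of $j$.
\end{proof}

\begin{lemma}\label{rect}
Let $\mathcal X,\mathcal Y$ be finite sets and $t\ge2$. Let $f$ be the indicator of a union of $t$ rectangles $\mathcal X_i\times\mathcal Y_i\subset\mathcal X\times\mathcal Y$. There is a function $g:\mathcal X\times\mathcal Y\to[0,1]$ such that $|f-g|$ has mean at most $2/t$, and $g$ is a sum of $\exp(O(t^{1/3}\log^2t))$ products $a(x)b(y)$ of $1$-bounded functions.
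\end{lemma}

\begin{proof}
Put $S(x)=\{i:x\in\mathcal X_i\}$ and $T(y)=\{i:y\in\mathcal Y_i\}$. Then $f(x,y)=0$ exactly when $S(x)\cap T(y)=\emptyset$. Let $s=\lceil t^{2/3}\rceil$ and $m=t^2$. For $V\subset\{1,\dots,t\}$, call $x$ \emph{useful} for $(V,y)$ if
\[
S(x)\cap T(y)=\emptyset\quad\text{and}\quad|S(x)\cap V|>s .
\]

Choose $x_1,\dots,x_m\in\mathcal X$ independently and uniformly. For each $y$, start from $V_0=\{1,\dots,t\}$. Put $V_j=V_{j-1}\setminus S(x_j)$ if $x_j$ is useful for $(V_{j-1},y)$, and $V_j=V_{j-1}$ otherwise. Write $V(y)=V_m$, and note that $T(y)\subset V(y)$. There are at most $t/s$ useful steps. For given $x_1,\dots,x_m$, the set $V(y)$ therefore takes at most $(m+1)^{t/s}$ values.

Let $\pi_j$ be the proportion of $x$ that are useful for $(V_j,y)$. The sequence $\pi_j$ is nonincreasing, and the expectation of $\sum_{j<m}\pi_j$ is the expected number of useful steps. So $\pi_m$ has expectation at most $t/(sm)\le1/t$. We fix $x_1,\dots,x_m$ so that $x$ is useful for $(V(y),y)$ for at most a proportion $1/t$ of the pairs $(x,y)$.

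The Chebyshev polynomial $C_D$ is bounded by $1$ on $[-1,1]$, and
\[
C_D(1+1/s)\ge\tfrac12\big(1+\sqrt{2/s}\big)^D\ge t
\]
for some $D\ll\sqrt s\log t$. Let
\[
\Theta(n)=\frac{C_D\big(1+(1-n)/s\big)^2}{C_D(1+1/s)^2}.
\]
Then $\Theta(0)=1$, and $0\le\Theta(n)\le1/t$ for $1\le n\le s$. Define
\[
g(x,y)=1-\one_{|S(x)\cap V(y)|\le s}\ \Theta\big(|S(x)\cap T(y)|\big).
\]
Since $T(y)\subset V(y)$, the polynomial is only evaluated in $\{0,\dots,s\}$. Thus $0\le g\le1$, and $|f-g|\le1/t$ unless $x$ is useful for $(V(y),y)$.

Finally, Newton's formula gives $\Theta(n)=\sum_{j\le\min(s,2D)}\theta_j\binom nj$ for $0\le n\le s$, with $|\theta_j|\le2^j$. Hence
\[
1-g(x,y)=\sum_V\ \sum_{|Z|\le\min(s,2D)}\theta_{|Z|}\ \one_{|S(x)\cap V|\le s,\ Z\subset S(x)}\ \one_{V(y)=V,\ Z\subset T(y)},
\]
where $V$ runs over the values of $V(y)$ and $Z$ over subsets of $\{1,\dots,t\}$. There are at most $(m+1)^{t/s}(t+1)^{2D}$ terms. We split each of them into $4^D$ equal parts.
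\end{proof}

\section{Preparatory work for the sums of type II}\label{prepII}

In this section and the next, $\delta\in(0,1)$ is fixed and $X$ is large in terms of $\delta$. Implied constants may depend on $\delta$, except in Lemma \ref{lift}, where they are absolute. We use the following theorem.

\begin{theorem}[\cite{OAI}]\label{zerofree}
No Dirichlet $L$-function, including $\zeta$, has a zero in the half-plane $\Re s>7/8$.
\end{theorem}

We need two standard consequences. They follow from Perron's formula exactly as under the generalized Riemann hypothesis, with $7/8$ in place of $1/2$. For a character $\chi$ of modulus at most $X$, for $|\tau|\le X^3$ and for $y,P\le X$,
\begin{equation}\label{qrh}
\sum_{m\le y}\mu(m)\chi(m)m^{i\tau}\ll y^{7/8}X^{o(1)},\qquad
\sum_{p\in\cP}\chi(p)p^{i\tau}\ll\frac{\one_{\chi\text{ principal}}\,P}{1+|\tau|}+P^{7/8}X^{o(1)} .
\end{equation}
The first bound also holds for $\lambda$.

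\begin{lemma}\label{short}
Let $P\ge X^\delta$, let $Q\le XP^{-3}$ be a positive integer and let $|t|\le X^2$. Then
\[
\sum_{X/2<n\le3X}\Big|\frac1{P^2}\sum_{0\le v<P^2}F_P(n+vQ)(n+vQ)^{it}\Big|^2\ll XP^{-1/9}.
\]
\end{lemma}

\begin{proof}
The inner average is $O(1)$, so it suffices to bound the sum of the moduli. By duality this sum equals $\sum_nF_P(n)n^{it}s(n)$, where $s$ is $1$-bounded, is supported in $(X/2,4X]$, and satisfies $|s(n+Q)-s(n)|\le2P^{-2}$.

We split according to $g=(n,Q)$, which takes $X^{o(1)}$ values. Each $g>P^{1/2}$ contributes $O(XP^{-1/2})$. Let $g\le P^{1/2}$, and write $n=gn'$, $Q'=Q/g$ and $X'=X/g$. Then $(n',Q')=1$ and $F_P(gn')=\sum_{pm=n'}\mu(gm)$. We may let $m$ run over $(X'/4P,4X'/P]$, so that all products $pm$ lie in $[X'/4,8X']$.

On each reduced class modulo $Q'$, interpolate $n'\mapsto s(gn')$ linearly. The interpolant is supported in the interior of $[X'/4,8X']$. As a function of $\log n'$ it has Lipschitz constant $O(X/P^2Q)$. Since $\log32<2\pi$, we may extend it with period $2\pi$. By Jackson's theorem it is within $O(1/P)$ of a trigonometric polynomial of degree $T=\lceil X/PQ\rceil$. Expanding also in Dirichlet characters, we get for $n'\in[X'/4,8X']$
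\[
\one_{(n',Q')=1}\,s(gn')=\sum_{\chi\bmod Q'}\ \sum_{|j|\le T}c(\chi,j)\chi(n')n'^{\,ij}+O(1/P),\qquad\sum_{\chi,j}|c(\chi,j)|^2\ll1 .
\]
The contribution of $g$ is therefore
\[
\ll\frac XP+\Big(\sum_{\chi,j}|\Pi(\chi,j)|^2\,|\mathcal M(\chi,j)|^2\Big)^{1/2},
\]
where $\Pi(\chi,j)=\sum_{p\in\cP}\chi(p)p^{i(t+j)}$ and $\mathcal M(\chi,j)=\sum_m\mu(gm)\chi(m)m^{i(t+j)}$. The discrete mean value theorem for Dirichlet polynomials \cite[Chapters 6 and 7]{Mo} gives
\[
\sum_{\chi,j}|\mathcal M(\chi,j)|^2\ll\Big(Q'T+\frac{X'}P\Big)\frac{X'}P\log X\ll\frac{X^2}{P^2}\log X .
\]

If $\chi$ is not principal, or if $|t+j|>P^{1/8}$, then $\Pi\ll P^{7/8}X^{o(1)}$ by \eqref{qrh}. These pairs contribute $X^{1+o(1)}P^{-1/8}$. For the remaining $O(P^{1/8})$ pairs we have $\mu(gm)\chi(m)=\mu(g)\mu(m)\one_{(m,Q)=1}$, so $\mathcal M\ll(X/P)^{7/8}X^{o(1)}$. They contribute $X^{7/8+o(1)}P^{3/16}$, which is smaller since $P^3\le X$.
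\end{proof}

The next lemma lifts property $\cH$ from scale $Y$ to scale $2PY$. The range of slowness is multiplied by about $P$ as well, and this is what allows us to iterate.

\begin{lemma}\label{lift}
There is an absolute constant $c_0>0$ with the following property. Let $P$ be large, $Y\ge P^4$, $\ell\ge P^3$, $0<\eta\le1$ and $\rho+P^{-1/2}\le c_0\eta^4$. Suppose that $A$ has property $\cH(Y,\ell,\rho,\eta)$. Then there are $(\ell P/2,2\rho)$-slow functions $s'_p$ such that
\[
A'(z)=\E_p\,A(z/p)s'_p(z/p)
\]
satisfies $\|A'\|^2\ge\eta^2PY/4$ and has property $\cH(2PY,\ell P/2,2\rho,\eta^4/128)$.
\end{lemma}

\begin{proof}
Let $Z=2PY$, and for $p,r\in\cP$ put $\kappa_{p,r}(z)=\frac{P^2}{pr}\,(s_r\overline{s_p})(z/pr)$. This function is $1$-bounded, and
\begin{equation}\label{kappa}
|\kappa_{p,r}(z+prn)-\kappa_{p,r}(z)|\le2\rho\qquad(n\in\Z,\ |n|\le\ell).
\end{equation}
Expanding \eqref{H} and substituting $z=pry$ gives
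\[
\E_{p,r}\int A(z/p)\overline{A(z/r)}\,\kappa_{p,r}(z)\,dz\ge\eta Z/2 .
\]
By the Cauchy--Schwarz inequality in $(r,z)$,
\begin{equation}\label{cs}
\E_{p,p'}\int_0^ZA(z/p)\overline{A(z/p')}\ \E_r\,\kappa_{p,r}(z)\overline{\kappa_{p',r}(z)}\,dz\ge\eta^2Z/4 .
\end{equation}

Along the progression $z+p\Z$, the function $\kappa_{p,r}$ depends locally only on the class of $\lfloor z\rfloor$ modulo $r$. We show that this class can be frozen. Fix $p,p'$. For $r\notin\{p,p'\}$ put
\[
g_r=\kappa_{p,r}\overline{\kappa_{p',r}},\qquad g_r^*(z)=\frac1r\sum_{0\le v<r}g_r(z+pp'v),\qquad h_r=g_r-g_r^*,
\]
and put $h_r=0$ for $r\in\{p,p'\}$. Let $0\le v\le4P^2$, and let $v_0$ be the remainder of $v$ modulo $r$. By \eqref{kappa} and $\ell\ge P^3$,
\[
h_r(z+pp'v)=g_r(z+pp'v_0)-g_r^*(z)+O(\rho).
\]
The main term has mean zero over $v_0$. For $r\ne r'$, the Chinese remainder theorem therefore gives
\[
\frac1{rr'}\sum_{0\le v<rr'}(h_r\overline{h_{r'}})(z+pp'v)\ll\rho .
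\]
Integrating in $z$, we get $\int_0^Zh_r\overline{h_{r'}}\ll\rho Z+P^4$. Since $|\cP|\ge P^{1/2}$, it follows that
\begin{equation}\label{orth}
\int_0^Z|\E_r\,h_r|^2\ll(\rho+P^{-1/2})Z .
\end{equation}

For $r\neq p$ and $\alpha\in\Z/r\Z$, define
\[
\kappa^\alpha_{p,r}(z)=\kappa_{p,r}(z+pw),\quad\text{where }0\le w<r\text{ and }\lfloor z\rfloor+pw\equiv\alpha\pmod r .
\]
Put $\kappa^\alpha_{p,p}=0$. Let $r\notin\{p,p'\}$, let $0\le v<r$ and let $\alpha\equiv\lfloor z\rfloor+pp'v\pmod r$. Then $z+pp'v$ and $z+pw$ differ by $prn$ with $|n|\le2P$. So $\kappa_{p,r}(z+pp'v)=\kappa_{p,r}^\alpha(z)+O(\rho)$, and the same holds for $p'$. As $v$ varies, $\alpha$ runs over $\Z/r\Z$. Hence
\[
g_r^*=\E_\alpha\,\kappa^\alpha_{p,r}\overline{\kappa^\alpha_{p',r}}+O(\rho).
\]
We insert this and \eqref{orth} in \eqref{cs}. The terms with $r\in\{p,p'\}$ cost $O(ZP^{-1/2})$, so the total error is $O\big((\rho+P^{-1/2})^{1/2}Z\big)$. If $c_0$ is small enough, we obtain
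\[
\E_r\,\E_\alpha\int\big|\E_p\,A(z/p)\kappa^\alpha_{p,r}(z)\big|^2dz\ge\eta^2Z/8 .
\]

Fix $r$ and $\alpha$ for which the integral is at least $\eta^2Z/8$, and set $s'_p(y)=\kappa_{p,r}^\alpha(py)$. This gives the bound for $\|A'\|$. When $y$ increases by an integer $u$, the point at which $\kappa_{p,r}$ is evaluated moves by a multiple of $p$ and keeps its class modulo $r$. It therefore moves by $prn$ with $|n|\le|u|/r+1$. By \eqref{kappa}, $s'_p$ is $(\ell P/2,2\rho)$-slow.

Finally, $\|A'\|^2=\int A(y)\,\E_p\,p\,s'_p(y)\overline{A'(py)}\,dy$. By the Cauchy--Schwarz inequality,
\[
\int\Big|\E_p\,A'(py)\,\frac p{2P}\overline{s'_p(y)}\Big|^2dy\ge\frac{\|A'\|^4}{4P^2Y}\ge\frac{\eta^4}{128}\cdot\frac{2PY}P .\qedhere
\]
\end{proof}

We now show that a Lipschitz function with property $\cH$ correlates with one fixed phase $y^{-it}$ on many short progressions.

\begin{proposition}\label{inverse}
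There are $c,C>0$, depending only on $\delta$, with the following property. Let
\[
P\ge X^\delta,\qquad P^{20}\le Y\le3X,\qquad1/Y\le\gamma\le X,\qquad X^{-c}\le\eta\le1/\log X .
\]
Let $A$ be $\gamma$-Lipschitz, supported in $[Y/4,Y]$, and have property $\cH(Y,P^4,1/P,\eta)$. Then there are an integer $1\le d\le\eta^{-C}$ and a real number $t$ with $|t|\le\gamma Y^2P^{-3}$ such that
\[
\int\Big|\frac1{P^2}\sum_{0\le v<P^2}A(y+dv)(y+dv)^{it}\Big|^2dy\ge\eta^CY .
\]
\end{proposition}

\begin{proof}
The exponents written $O(1)$ below depend only on $\delta$. We take $c$ so small that each quantity $\eta^{O(1)}$ that occurs exceeds $P^{-1/10}$. Since $\eta\le1/\log X$, constants and powers of $\log X$ can be absorbed into these quantities.

Put $U=P^4$ and $w_u=(U-|u|)/U^2$. For $1\le d<U$ and $g\in L^2(\R)$, define
\begin{equation}\label{Nd}
\cN_d(g)=\sum_{\substack{|u|<U\\ d\mid u}}w_u\int g(y+u)\overline{g(y)}\,dy
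=\frac1d\sum_{a\bmod d}\Big\|\frac1U\sum_{0\le u<U}g(\cdot+u)\,e(au/d)\Big\|^2\ \ge0 .
\end{equation}
Write $A_t(y)=A(y)y^{-1/2+it}$, and let $\Gamma$ be the supremum of $\cN_d(A_t)$ over $t\in\R$ and $1\le d<U$. The first three steps show that $\Gamma\ge\eta^{O(1)}$.

\smallskip
\emph{Step 1: lifting.} Let $k=\lceil7/\delta\rceil$ and $M=P^k$, so that $M\ge X^7$. Apply Lemma \ref{lift} $k$ times. The $j$th application gives functions $s_p^{(j)}$ that are $((P/2)^jU,\,2^j/P)$-slow. The last one gives a $1$-bounded function $\Phi$, supported in $[0,2^kMY]$, with $\|\Phi\|^2\ge\eta^{O(1)}MY$. Explicitly, with $m=p_1\cdots p_k$,
\[
\Phi(z)=\E_{p_1,\dots,p_k}\,(A\,s_{p_1,\dots,p_k})(z/m),\qquad
s_{p_1,\dots,p_k}(y)=\prod_{j=1}^ks^{(j)}_{p_j}(p_1\cdots p_{j-1}y).
\]
For large $P$ we have $(2P)^{j-1}\le(P/2)^j$ for all $j\le k$. So $s_{p_1,\dots,p_k}$ is $(U,O(1/P))$-slow.

Put $g_m(y)=A(y)\overline{\Phi(my)}$. Then $\|\Phi\|^2=\E_{p_1,\dots,p_k}\,m\int g_m\,s_{p_1,\dots,p_k}$. In the integral we may replace $g_m(y)$ by $U^{-1}\sum_{0\le u<U}g_m(y+u)$, at a cost of $O(Y/P)$. The Cauchy--Schwarz inequality then gives
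\[
\E_{p_1,\dots,p_k}\,\cN_1(g_m)\ge\eta^{O(1)}Y .
\]
Fix a Lipschitz function $W:\R\to[0,1]$, equal to $1$ on $[1,2^k]$ and supported in $[1/2,2^{k+1}]$. Each $m$ arises at most $k!$ times, and $|\cP|^k\gg M(\log X)^{-k}$. By positivity,
\[
\frac1M\sum_{m\in\Z}W(m/M)\,\cN_1(g_m)\ge\eta^{O(1)}Y .
\]
The term $u=0$ of \eqref{Nd} contributes $O(Y/U)$ to the left side. If $\Sigma$ denotes the contribution of the terms with $u>0$, we conclude that
\begin{equation}\label{lower}
2\Re\Sigma\ge\eta^{O(1)}Y .
\end{equation}

\smallskip
\emph{Step 2: from integer to real dilations.} For $1\le u<U$, let $\Psi_u(y)=A(y+u)\overline{A(y)}$. For real $z$ and $h>0$ put
\[
k_u(z,h)=\frac{u\,w_u}{Mh}\,W\Big(\frac h{uM}\Big)\Psi_u\Big(\frac{uz}h\Big),\qquad
K_d=\sum_{1\le u<U,\ d\mid u}\frac{k_u}u ,
\]
and extend these functions by $0$ to $h\le0$. For $\phi\in L^2(\R)$ and real $m>0$, the substitution $z=my$ gives
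\begin{equation}\label{subst}
w_u\frac{W(m/M)}M\int\overline{\phi(my+mu)}\,\phi(my)\Psi_u(y)\,dy=\int\overline{\phi(z+mu)}\,\phi(z)\,k_u(z,mu)\,dz .
\end{equation}
We take $\phi=\Phi$ and $h=mu$, and we use $\one_{u\mid h}=u^{-1}\sum_{d\mid u}\sum_{a\bmod d,\,(a,d)=1}e(ah/d)$. This gives
\[
\Sigma=\sum_{a/d}\ \sum_{h\in\Z}\int\overline{\Phi(z+h)}\,\Phi(z)\,e(ah/d)\,K_d(z,h)\,dz ,
\]
where $a/d$ runs over the reduced fractions modulo $1$ with $d<U$.

Cut $\R$ into the intervals $B_j=[jU^2,(j+1)U^2)$. For $0\le\omega<1$, let $\phi_{\omega,a/d}$ be the step function whose value on $B_j$ is
\[
\frac1{U^2}\sum_{n\in B_j\cap\Z}\Phi(\omega+n)\,e(-an/d).
\]
The function $K_d$ has Lipschitz constant $O(X^2M^{-3})$, and $U^2\le X$. So $K_d(z,z'-z)$ varies by $O(X^3M^{-3})$ on each square $B_j\times B_{j'}$. Only the region $0\le z,z'\ll MX$ matters, and there are at most $X$ fractions. Write $z=\omega+n$ and $z+h=\omega+n'$, and compare both the sum and the integral below with their versions in which $K_d(z,z'-z)$ is constant on each square. We get
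\begin{equation}\label{cont}
\Sigma=\int_0^1\sum_{a/d}\iint\overline{\phi_{\omega,a/d}(z+h)}\,\phi_{\omega,a/d}(z)\,K_d(z,h)\,dz\,dh\,d\omega+O(X^6/M).
\end{equation}
The fractions are $U^{-2}$-separated modulo $1$. The large sieve inequality thus gives $\sum_{a/d}|\phi_{\omega,a/d}|^2\le2$ pointwise, and so
\begin{equation}\label{sieve}
\sum_{a/d}\|\phi_{\omega,a/d}\|^2\ll MY .
\end{equation}

\smallskip
\emph{Step 3: the Mellin transform.} Let $\phi$ be one of the step functions. Integrate \eqref{subst} over real $m$, and sum over the multiples $u$ of $d$. Since the term $u=0$ and $\cN_d$ itself are nonnegative, we get
\[
2\Re\iint\overline{\phi(z+h)}\,\phi(z)\,K_d(z,h)\,dz\,dh\le\frac1M\int_0^\infty\cN_d\big(A\,\overline{\phi(m\,\cdot)}\big)\,dm .
\]
Let $\widetilde\phi(t)=\int_0^\infty\phi(z)z^{-1/2+it}dz$. For $y,y'>0$, Plancherel's theorem gives
\[
\int_0^\infty\overline{\phi(my')}\,\phi(my)\,dm=\frac1{2\pi}\int|\widetilde\phi(t)|^2\,y'^{\,-1/2+it}\,y^{-1/2-it}\,dt .
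\]
Therefore
\[
\int_0^\infty\cN_d\big(A\,\overline{\phi(m\,\cdot)}\big)\,dm=\frac1{2\pi}\int|\widetilde\phi(t)|^2\,\cN_d(A_t)\,dt\le\Gamma\|\phi\|^2 .
\]
With \eqref{cont} and \eqref{sieve}, this shows that $2\Re\Sigma\le O(\Gamma Y+1)$. By \eqref{lower}, there are $t$ and $d<U$ with $\cN_d(A_t)\ge\eta^{O(1)}$.

\smallskip
\emph{Step 4: the sizes of $d$ and $t$.} We have $\|A_t\|\ll1$, so $\cN_d(A_t)\ll1/d$. Hence $d\le\eta^{-O(1)}$. For $u\ge1$ and $t\neq0$, one integration by parts gives
\[
\Big|\int A_t(y+u)\overline{A_t(y)}\,dy\Big|\le\frac1{|t|u}\int\Big|\frac d{dy}\Big(\Psi_u(y)\sqrt{y(y+u)}\Big)\Big|\,dy\ll\frac{\gamma Y^2}{|t|u}.
\]
Thus $\cN_d(A_t)\ll U^{-1}(1+\gamma Y^2|t|^{-1}\log U)$, which forces $|t|\le\gamma Y^2P^{-3}$.

Translating $g$ by $dv$ changes each average on the right of \eqref{Nd} by at most $2dv\|g\|/U$ in norm. Hence
\[
\cN_d(A_t)^{1/2}\le\Big\|\frac1{P^2}\sum_{0\le v<P^2}A_t(\cdot+dv)\Big\|+O(dP^{-2}).
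\]
On the relevant range, $(y+dv)^{-1/2}=y^{-1/2}(1+O(P^3/Y))$ and $y\asymp Y$. The proposition follows.
\end{proof}

\section{Sums of type II}\label{typeII}

\begin{theorem}\label{thmII}
There is $c_1=c_1(\delta)>0$ with the following property. Let $P\ge X^\delta$, let $H,L\ge P^{20}$ and let $R\le XP^{-20}$. Then every $(H,R,L)$-product $ab$ satisfies
\[
\Big|\sum_{X<n\le2X}F_P(n)a(n)b(n)\Big|\le X^{1-c_1}.
\]
\end{theorem}

\begin{proof}
Put $\eta=X^{-c_1}$, and suppose that the modulus of the sum exceeds $\eta X$. We may assume that $C\ge1$ in Proposition \ref{inverse}. We take $c_1$ so small that $\eta^5\ge X^{-c}$ and $\eta^{5C}\ge P^{-1/10}$.

We first smooth $b$. Let $b_0=b\,\one_{(X,2X]}$ and
\[
\beta(n)=\frac1{P^7}\sum_{0\le u<P^7}b_0(n+Ru).
\]
The number of $n$ with $\beta(n)\ne b_0(n)$ is $O\big((X/RL+1)RP^7\big)=O(XP^{-13})$. Also
\begin{equation}\label{beta}
|\beta(n+Ru)-\beta(n)|\le2|u|P^{-7}\qquad(n,u\in\Z).
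\end{equation}

Next we replace $a$ by a local average of $F_P\beta$. Put $h_0=P^{10}$ and
\[
G(x)=\frac\delta2\,(F_P\beta)(\lfloor x\rfloor),\qquad
G^*(x)=\frac1{h_0}\int_0^{h_0}G(x+h)\,dh,\qquad
D(x)=\frac1{h_0}\int_0^{h_0}G^*(x-h)\,dh .
\]
These functions are $1$-bounded and supported in $[3X/4,3X]$, and $D$ is $(2/h_0)$-Lipschitz. The function $a(\lfloor\cdot\rfloor)$ is constant on $[x,x+h_0]$ for all $x\in[0,3X]$ outside a set of measure $O(XP^{-10})$. Hence $|\int G^*(x)a(\lfloor x\rfloor)\,dx|\gg\eta X$, and so
\[
\int G\,\overline D=\|G^*\|^2\gg\eta^2X .
\]
Opening $F_P$, we get
\[
\Big|\sum_{m\le2X/P}\mu(m)\sum_{p\in\cP}\overline{D(pm)}\,\beta(pm)\Big|\gg\eta^2X .
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{afterCS}
\sum_m\big|\E_p\,\overline{D(pm)}\,\beta(pm)\big|^2\gg\eta^4X/P .
\end{equation}

Now set
\[
A(y)=\overline{D(Ry)},\qquad s_p(y)=\beta(p\lfloor Ry\rfloor),\qquad Y=3X/R,\qquad\gamma=2R/h_0 .
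\]
Then $A$ is $\gamma$-Lipschitz and supported in $[Y/4,Y]$. By \eqref{beta}, each $s_p$ is $(P^4,1/P)$-slow. Since $A(py)=\overline{D(p\lfloor Ry\rfloor)}+O(P^{-9})$, the bound \eqref{afterCS} shows that $A$ has property $\cH(Y,P^4,1/P,\eta^5)$. Proposition \ref{inverse} gives $d\le P^{1/10}$ and $|t|\ll X^2/(Rh_0P^3)$ such that, with $Q=dR$,
\[
\int\Big|\frac1{P^2}\sum_{0\le v<P^2}D(x+vQ)(x+vQ)^{-it}\Big|^2dx\ge XP^{-1/10}.
\]

The function $D$ is an average of translates $G(\cdot+h)$ with $|h|\le h_0$. By convexity, there is such an $h$ with
\[
\int\Big|\frac1{P^2}\sum_{0\le v<P^2}G(x+vQ)(x-h+vQ)^{-it}\Big|^2dx\ge XP^{-1/10}.
\]
Where the integrand is nonzero, $n=\lfloor x\rfloor$ lies in $(X/2,3X]$, and
\[
\Big(\frac{x-h+vQ}{x-h}\Big)^{-it}-\Big(\frac{n+vQ}n\Big)^{-it}\ll\frac{|t|P^2Qh_0}{X^2}\ll\frac dP .
\]
Moreover $\beta(n+vQ)=\beta(n)+O(dP^{-5})$ by \eqref{beta}. It follows that
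\[
\sum_{X/2<n\le3X}\Big|\frac1{P^2}\sum_{0\le v<P^2}F_P(n+vQ)(n+vQ)^{-it}\Big|^2\gg XP^{-1/10}.
\]
Since $Q\le XP^{-3}$ and $|t|\le X^2$, this contradicts Lemma \ref{short}.
\end{proof}

\section{End of the estimate}\label{end}

We pass from $F_P$ to $\mu$ with the Tur\'an--Kubilius inequality, as in \cite{Ka}. This step saves only a constant. It must therefore be applied to a bounded function, before that function is expanded into products.

\begin{theorem}\label{twowindows}
For $\varepsilon,\delta\in(0,1)$ there is $c_2(\varepsilon,\delta)>0$ such that the following holds for all large $X$. Let $H,L\ge X^\delta$ and $RL\le X$. Let $g$ be a sum of at most $X^{c_2(\varepsilon,\delta)}$ $(H,R,L)$-products, and suppose that $|g(n)|\le1$ for $1\le n<X$. Then
\[
\Big|\sum_{1\le n<X}\mu(n)g(n)\Big|\le\varepsilon X .
\]
\end{theorem}

\begin{proof}
Let $\delta'>0$ be small in terms of $\varepsilon$ and $\delta$. Let $P$ run over the powers of $2$ in $[X^{\delta'},X^{\delta/30}]$, and let $\mathcal Q$ be the union of the corresponding sets $\cP$. Put
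\[
\mathcal L=\sum_{p\in\mathcal Q}\frac1p=\log\frac\delta{30\delta'}+o(1),
\]
and let $\omega(n)$ be the number of primes of $\mathcal Q$ dividing $n$. The Tur\'an--Kubilius inequality gives $\sum_{n\le X}(\omega(n)-\mathcal L)^2\ll X\mathcal L$. We have $\mu(n)=-\mu(n/p)$ when $p\mid n$ and $p^2\nmid n$. Hence, with an absolute implied constant,
\[
\sum_{n\le X}\Big|\mu(n)+\frac1{\mathcal L}\sum_PF_P(n)\Big|\ll X\mathcal L^{-1/2}+X^{1-\delta'} .
\]
We fix $\delta'$ so that the left side is at most $\varepsilon X/3$ for large $X$.

Apart from at most $\varepsilon X/3$ integers, the range $1\le n<X$ is a union of $O_\varepsilon(1)$ intervals $(X',2X']$ with $X'\gg\varepsilon X$. On each of them, Theorem \ref{thmII} applies with parameter $\delta'$, to every $P$ and to every product in $g$. Take $c_2=c_1(\delta')/2$. The sums of $F_Pg$ then contribute $O_\varepsilon(X^{1-c_2}\log X)$ in total.
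\end{proof}

\section{Choice of the windows}\label{windows}

\begin{proof}[Proof of Theorem \ref{uniform}]
Let $X=q^N$. Let $f_i(n)$ be $1$ if $G_i$ generates the $N$-digit word of $n$, and $0$ otherwise. The function $f$ is a multilinear polynomial in $f_1,\dots,f_r$ with coefficients $O_r(1)$. After changing $\varepsilon$ and $r$, we may therefore assume that $f=f_1\cdots f_r$, where the empty product is allowed. It is enough to prove the bound $4\varepsilon X$.

Take $J\ge2$ with $4r/(J-1)\le\varepsilon$. For $1\le j\le J$ define
\[
\delta_1=\tfrac12,\qquad\delta_{j+1}=\tfrac12\min\big(\delta_j,\ c_2(\varepsilon,\delta_j/4)\big),\qquad
W_j=\big[\lfloor\delta_{j+1}N\rfloor,\ \lfloor\delta_jN\rfloor\big).
\]
These windows are disjoint, and very few digits lie below each of them in comparison with its length.

Let $\mathsf A$ be a nonterminal of $G_i$ and let $I$ be a window. Let $E_i(\mathsf A,I)$ be the set of $0\le n<X$ whose word satisfies two conditions:
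\begin{itemize}
\item its factor in the positions $I$ can be derived from $\mathsf A$;
\item the word obtained by replacing this factor by $\mathsf A$ can be derived from the start symbol.
\end{itemize}
The first condition involves only the digits in $I$, and the second only the digits outside $I$. We have $f_i=1$ on $E_i(\mathsf A,I)$.

For a pair $\pi=\{W_j,W_l\}$, let $f_i^\pi$ be the indicator of the union of the sets $E_i(\mathsf A,I)$ for which $I$ separates $W_j$ and $W_l$. Then $f_i^\pi\le f_i$. By Lemma \ref{tree}, for given $n$ and $i$ we have $f_i^\pi(n)=f_i(n)$ for all but at most $2J$ pairs. By averaging, there is a pair $\pi$, with $j<l$, such that
\[
\sum_{i\le r}\ \sum_{n<X}\big(f_i(n)-f_i^\pi(n)\big)\le\frac{4r}{J-1}X\le\varepsilon X .
\]

Fix the digits outside $W_j\cup W_l$. As a function of the digits in $W_j$ and the digits in $W_l$, each $f_i^\pi$ is then the indicator of a union of $t=\lceil N^{3-\kappa}\rceil$ rectangles, some possibly empty. Apply Lemma \ref{rect} for each choice of the fixed digits, and multiply the approximations over $i$. Since $t^{1/3}\log^2t=o(N)$, we obtain a function $g$ with values in $[0,1]$ such that
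\[
\sum_{n<X}|f(n)-g(n)|\le2\varepsilon X,\qquad g=\sum_{k\le K}a_kb_k,\qquad K=X^{o(1)}.
\]
Here $a_k$ and $b_k$ are $1$-bounded, $a_k$ ignores the digits in $W_l$, and $b_k$ ignores the digits in $W_j$.

Put
\[
R'=q^{\lfloor\delta_{l+1}N\rfloor},\qquad H=q^{\lfloor\delta_lN\rfloor},\qquad R=q^{\lfloor\delta_{j+1}N\rfloor},\qquad L=q^{|W_j|}.
\]
Then $R'\mid H\mid R$ and $RL\le X$, and $H,L\ge X^{\delta_l/4}$ for large $N$. The function $a_k$ depends only on $n\bmod R'$ and $\lfloor n/H\rfloor$. Split according to $n\bmod R'$, and absorb the indicator of the class into $b_k$. This writes $a_kb_k$ as a sum of $R'$ $(H,R,L)$-products.

Such a product remains one after multiplication by
\[
e(\vartheta n)=e\big(\vartheta H\lfloor n/H\rfloor\big)\,e\big(\vartheta(n\bmod H)\big).
\]
At a cost of at most $2H\le2X^{1/2}$, we may assume that $\mathcal I$ is a union of intervals $[mH,(m+1)H)$. Then $\one_{\mathcal I}(n)\,g(n)\,e(\vartheta n)$ is $1$-bounded, and it is a sum of at most $KR'\le X^{c_2(\varepsilon,\delta_l/4)}$ $(H,R,L)$-products. Theorem \ref{twowindows}, with $\delta=\delta_l/4$, bounds its correlation with $\mu$ by $\varepsilon X$. Adding the errors gives $4\varepsilon X$.
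\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix grammars in Chomsky normal form for the languages involved. For $q^{N-1}\le n<q^N$, the expansion of $n$ is its $N$-digit word. Apply Theorem \ref{uniform} to $\mathcal I=[q^{N-1},q^N)\cap[1,x]$ and sum over $N$. For every $\varepsilon>0$, this bounds the sum by $2q\varepsilon x+O_{\varepsilon,E}(1)$.
\end{proof}

\section{Positive entropy}\label{entropy}

We give a set $E$, context-free in base $2$, whose indicator sequence contains every finite binary word. Other sequences of full entropy that are orthogonal to $\mu$ were found in \cite{DMRS}.

Let $h$ be the morphism $0\mapsto00$, $1\mapsto01$, and let $\widetilde w$ be the reversal of $w$. Let $E$ be the set of integers whose expansion has the form
\[
u\ 10\ h(w)\ 10\ v\ 11\ \widetilde w,\qquad u\in\big(10\,\{00,01\}^*\big)^*,\quad v\in\{00,01,10\}^*,\quad w\in\{0,1\}^*.
\]
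A pushdown automaton recognises these words by guessing where $h(w)$ begins, pushing $w$, and popping it after the block $11$.

Given $\{w_1,\dots,w_m\}\subset\{0,1\}^k$, consider the prefix $10\,h(w_1)\,10\cdots h(w_m)\,10\,11$. When a word of the language is cut from the left into blocks of two letters, the first block $11$ marks the start of $\widetilde w$. So our prefix followed by $y\in\{0,1\}^k$ belongs to the language exactly when $\widetilde y$ is one of the $w_i$. Every subset of $\{0,1\}^k$ can be prescribed in this way. Hence every binary word of length $2^k$ occurs in the sequence $\one_E$.

\section{Limits of the method}\label{limits}

Trial division computes $\mu(n)$ in space linear in the number of digits of $n$. The expansions of the integers with $\mu(n)=1$ therefore form a context-sensitive language, and the sum of $\mu$ over these integers up to $x$ is asymptotic to $3x/\pi^2$. So the context-free languages are the largest class of the Chomsky hierarchy for which Theorem \ref{main} holds.

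Theorem \ref{thmII} saves a power of $X$, but Sections \ref{end} and \ref{windows} lose this saving, and we claim no explicit rate in Theorem \ref{main}. Nor do we obtain a prime number theorem. Our type II estimate needs a factor of $n$ that is much shorter than both windows, and Vaughan's identity does not always provide one.

\end{document}
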